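# Non-round embedded self-shrinking spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that an embedded self-shrinker diffeomorphic to $S^n$ must be round. Counterexamples exist whenever $n+1$ is divisible by a sufficiently large power of two, and their number is unbounded. In every large dimension we also construct a non-flat properly embedded self-shrinker diffeomorphic to $\mathbb R^n$. The proofs use no computer assistance.

## 1. Introduction

A hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ is a *self-shrinker* if $H=\frac12\langle x,\nu\rangle$, that is, if it is critical for $\int_\Sigma e^{-|x|^2/4}$. Self-shrinkers model the singularities of mean curvature flow. A basic question is how far an embedded self-shrinker is determined by its topology.

**Previous results.** For hypersurfaces of revolution, Kleene and Møller [KM] showed that the only embedded examples are the plane, the cylinder, the round sphere and doughnuts $S^1\times S^{n-1}$. Ma, Muhammad and Møller [MMM] proved entropy bounds, compactness and finiteness theorems for the doughnuts. Recent preprints show that Angenent's doughnut is the only one: see Duan [Du] for $n=2$, Peng [Pe] under a reflection symmetry, and Perdomo–Wei [PW] in general. Without rotational symmetry, Palasek [Pa] has found a second torus in $\mathbb R^3$.

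For spheres, the conjecture is that *the round sphere is the only embedded self-shrinker diffeomorphic to $S^n$*. It holds if $H\ge0$ (Huisken [Hu]) and for hypersurfaces of revolution [KM]. Brendle [Br] proved it for $n=2$, and also showed that a properly embedded self-shrinker diffeomorphic to $\mathbb R^2$ is flat. Non-round immersed spheres exist [DK]. For $n\geq3$ the conjecture was open [CLW, Remark 1.2].

**New results.**

**Theorem A.** *For every $N\ge1$ there is $k_0$ such that, whenever $2^{k_0}$ divides $n+1$, the space $\mathbb R^{n+1}$ contains $N$ pairwise non-congruent smooth embedded self-shrinkers which are diffeomorphic to $S^n$ and are not round. They are isotopic to the round sphere.*

**Theorem B.** *For every sufficiently large $n$, the space $\mathbb R^{n+1}$ contains a smooth properly embedded self-shrinker which is diffeomorphic to $\mathbb R^n$ and is not a hyperplane.*

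The same construction applies to Chern's spherical Bernstein problem.

**Theorem C.** *For every $N$ and all sufficiently large $n$, the round $S^{n+1}$ contains $N$ pairwise non-congruent, non-equatorial embedded minimal hypersurfaces diffeomorphic to $S^n$.*

Existence of such minimal hyperspheres is due to Hsiang [Hs] in several low dimensions and to Tomter [To] in even ambient dimensions. Qin, Wang and Zhou [QWZ] treat the remaining odd dimensions with computer assistance. Theorem C gives a computer-free proof, and arbitrarily many examples, in all large dimensions.

Our dimension thresholds are not explicit, and we do not decide the conjecture in low dimensions.

**Strategy.** We first find an S-shaped plane curve which is stationary for the density $e^{-y^2/2-2\theta^2}$ (§3). A gluing theorem with dimension-free estimates (§4) is then applied twice. The first application turns the curve into a nondegenerate stationary hypersurface of $\mathbb R\times\mathbb R^d$, which is a graph except for a compact fold (§5). The second inserts this fold into a high-dimensional round sphere (§6).

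The Gaussian limit of spheres is classical. Y. Zhang [Zh] has used it to transfer closed Gaussian solutions, whereas ours are noncompact. The Clifford construction in §6 comes from Ferus–Karcher–Münzner [FKM] and Radeschi [Ra]. For standard elliptic theory we refer to [GT, LU].

## 2. Seeds

A hypersurface is *stationary* for a density if it is critical for the weighted area. On $\mathbb R\times\mathbb R^k$, with coordinates $(y,\theta)$, consider the density $e^{-F}$ with $F=\frac12y^2+\frac a2|\theta|^2$. A stationary hypersurface $S$ with unit normal $(\nu_y,\nu_\theta)$ has weighted measure $\mu$, drift Laplacian $\mathcal L=\Delta_S-\nabla F\cdot\nabla$, and Jacobi operator
$$L=\mathcal L+|\mathrm{II}|^2+\nu_y^2+a|\nu_\theta|^2 .$$
Translating $S$ gives $L\nu_\theta=a\nu_\theta$.

**Definition.** A *seed of type $(k,a)$* is a connected, properly embedded stationary hypersurface $S$ such that, for some $R_0$:

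1. $S\cap\{|\theta|\le R_0\}$ is compact;
2. over $\{|\theta|\ge R_0\}$, $S$ is a graph $y=\tau_0(\theta)$ with $|D^i\tau_0|\le C|\theta|^{1/2-i}$ for $i=0,1,2$;
3. $L$ has no kernel in $L^2(\mu)$.

Conditions 1 and 2 make $|\mathrm{II}|$ bounded, so $L$ is essentially self-adjoint.

We use curves $\theta=u(y)$ of type $(1,4)$, for which we put $h(u)=4u$. We also use hypersurfaces $|\theta|=u(y)$ of type $(d,2)$, for which we put $h(u)=2u-(d-1)/u$. Write $u'=\tan\alpha$ and $K=\alpha'$. Let $s$ be arclength and $\kappa=K\cos\alpha$ the curvature of the profile. The stationarity equation and its derivative are
$$K=y\tan\alpha-h(u),\qquad K'=yK\sec^2\alpha-(h'(u)-1)\tan\alpha. \tag{2.1}$$

**Lemma 2.1.** *Suppose that for all large $u$ the profile is a graph $y=\tau(u)$ with $\tau>0$, $\tau'>0$ and $K\ge0$. Then $|\tau^{(i)}|\le Cu^{1/2-i}$ for $i=0,1,2$.*

*Proof.* The inequality $K\ge 0$ says $\tau'\le\tau/h$, which gives the cases $i=0,1$. For large $u$, (2.1) gives $dK/du\ge K(K+h)-3$. If the right side were ever positive, $K$ would blow up at finite $u$. So $K\le3/h$. Finally, $\tau''=-K\tau'(1+\tau'^2)$. ∎

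We also use the standard Hardy principle. Let $\mathcal B$ be a Sturm–Liouville operator that is symmetric for the weight $w$. If $g>0$ and $\mathcal Bg\le-Wg$ on an open interval, then $-\int v\mathcal Bv\,w\ge\int Wv^2w$, in the sense of forms, for $v$ vanishing at the finite endpoints.

## 3. The planar seed

In this section $h=4u$, and we write $\eta$ in place of $u$. Thus
$$K=y\eta'-4\eta,\qquad K'=\sec^2\alpha\,\big(yK-\tfrac32\sin2\alpha\big). \tag{3.1}$$
The energy $\mathcal E=\log\sec\alpha+2\eta^2$ satisfies $\mathcal E'=y\eta'^2$.

**Lemma 3.1.** *There is an odd solution $\eta$ on $\mathbb R$ with $\eta'(0)<0$ and $0<yK\le\frac32$ for $y>0$. On $(0,\infty)$ it has a minimum $-A$ at a point $m$ and a single zero $b>m$. Moreover,*
$$A<\tfrac4{15},\qquad m>\tfrac34,\qquad b^2<\tfrac73,\qquad \sec^2\alpha\le e^{2\mathcal E}<\tfrac43\ \text{ on }[0,m],$$
*and $K\eta\le\tan^2\alpha$ for $y>b$.*

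*Proof. Existence.* Solve with $\eta(0)=0$ and $\eta'(0)=-\sigma<0$. Then $K(0)=0$ and $K'(0)>0$. Let $(0,T)$ be the maximal interval on which the solution exists and $K>0$.

Let $\mathcal U$ be the set of $\sigma$ for which $K$ has a positive zero. Let $\mathcal O$ be the set for which $yK>\frac32$ somewhere in $(0,T)$. By (3.1), a first zero of $K$ is simple, and $K$ keeps increasing once $yK>\frac32$. So these sets are open and disjoint.

As $\sigma\to0$, the function $-\eta/\sigma$ tends to the solution
$$\varphi=y-\tfrac12y^3+\tfrac1{40}y^5+\tfrac1{1680}y^7+\cdots$$
of $\varphi''-y\varphi'+4\varphi=0$. Its coefficients obey $a_{j+2}=\frac{j-4}{(j+1)(j+2)}a_j$. Since $\varphi''$ changes sign on $(0,\infty)$, small $\sigma$ lie in $\mathcal U$.

Suppose $\sigma\notin\mathcal O$. The bound on $yK$ and (3.1) prevent blow-up at a finite $T$. The function $K$ increases while $\alpha\le0$, and it is positive while $\alpha>0$ and $\eta\le0$. So the points $m<b<T$ exist. Monotonicity of $\mathcal E$ gives $\sigma\le\eta'(b)$, and convexity then gives $2A\le b\eta'(b)=K(b)$.

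On $[b,T)$ we have $K'\ge(K^2-3)\tan\alpha$. Hence $K(b)\le\sqrt3$, since otherwise $K$ would increase forever. Thus $A\le\sqrt3/2$ and $1+\sigma^2\le e^{4A^2}\le e^3$. So large $\sigma$ lie in $\mathcal O$. By connectedness some $\sigma$ lies in neither set. For it $T=\infty$, and we extend $\eta$ as an odd function.

*Bounds for $A$ and $m$.* On $[0,m]$ we have $\eta'^2\le e^{t}-1$, where $t=4(A^2-\eta^2)$. The inequality $(e^t-1)^{-1/2}\ge t^{-1/2}(1-t/4)$, integrated in $\eta$, gives
$$m\ge\tfrac\pi4\big(1-\tfrac12A^2\big).$$
Next, $(yK-\alpha)'=y\sec^2\alpha\,(yK-\frac32\sin2\alpha)$, and
$$\max_{\alpha\ge0}\big(\tfrac32\sin2\alpha-\alpha\big)=\sqrt2-\tfrac12\arccos\tfrac13<\tfrac45 .$$
If $mK(m)=4Am$ were at least $\frac45$, then $yK-\alpha$ would increase to infinity. Therefore $\frac\pi4A(1-\frac12A^2)<\frac15$. The left side is concave in $A$ and exceeds $\frac15$ at $\frac4{15}$ and at $\frac{\sqrt3}2$. So $A<\frac4{15}$, which gives $m>\frac34$ and $e^{4A^2}<\frac43$.

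*Bound for $b$.* On $(0,b)$ the positive concave function $\zeta=-\eta$ satisfies $\zeta''-y\zeta'+4\zeta=\zeta''\sin^2\alpha\le0$. By Sturm comparison, $\varphi>0$ on $(0,b)$. At $y^2=\frac73$ the series gives $\varphi/y<1-\frac76+\frac{49}{360}+0.01<0$.

*The last inequality.* For $y\ge b$ put $p=K\cot\alpha$ and $Z=4K\eta/\sin^2\alpha$. Then $Z(b)=0$ and
$$p'=Z-3,\qquad (\log Z)'=\frac{p'}p+\frac{4p}{Z\cos^2\alpha}-p(1-\tan^2\alpha).$$
Thus $Z'>0$ wherever $Z=3$. If $Z$ reached $3$, it would stay above $3$. Then $p$ and $K=p\tan\alpha$ would increase forever, contradicting $yK\le\frac32$. So $Z<3$. ∎

Put
$$w=e^{-\mathcal E-y^2/2}=\cos\alpha\,e^{-F},\qquad \mathcal Av=w^{-1}(w\cos^2\!\alpha\;v')'=(\cos^2\!\alpha\;v')'-yv'.$$
The linearization of (3.1) is $\mathcal A+4$. It is unitarily equivalent to $L$ under $v\mapsto v\cos\alpha$. Let
$$Q(v)=\int(\cos^2\alpha\,v'^2-4v^2)\,w\,dy.$$
The spectrum $0=E_0<E_1<\cdots$ of $-\mathcal A$ on $L^2(w\,dy)$ is discrete. This follows from inequality (5.1) below, whose proof applies verbatim here. Differentiating (3.1) gives
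$$\begin{aligned}(\mathcal A+3)\eta'&=0,& (\mathcal A+4)\eta&=-2K\sin^2\alpha,\\ (\mathcal A+4)(y\eta')&=2K\cos^2\alpha,\qquad& (\mathcal A+4)(\eta\sec\alpha)&=(\kappa^2-3\sin^2\alpha)\,\eta\sec\alpha.\end{aligned}\tag{3.2}$$

**Lemma 3.2.** *We have $\frac34<E_1<2$, $E_2=3$ and $E_3>4$. In particular, the graph of $\eta$ is a seed of type $(1,4)$.*

*Proof.* The eigenfunction $\eta'$ has two zeros, so $E_2=3$. By (3.2), the odd function $K$ satisfies $(\mathcal A+2)K=6K\sin^2\alpha$, so $E_1<2$. For $y>0$, the function $g=\int_0^y\sec^2\alpha$ satisfies $-\mathcal Ag=y\sec^2\alpha>\frac34g$. So $E_1>\frac34$.

Let $y_1\in(m,b)$ be the point where $-\eta=y\tan^3\alpha$. Put $\alpha_1=\alpha(y_1)$ and $\lambda=\tan^2\alpha_1$. Then
$$2A^2\le\mathcal E(y_1)\le\tfrac12\lambda+\tfrac{14}3\lambda^3 .$$
Since $A<\frac4{15}$, this forces $\lambda>2.8A^2$.

On $(y_1,\infty)$ the function $\eta+\lambda y\eta'$ is positive, and its image under $\mathcal A+4$ is $2K\cos^2\alpha\,(\lambda-\tan^2\alpha)<0$.

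On $(0,y_1)$ the function $g=\sec\alpha\,(-\eta-\lambda\sec\alpha_1\,y\sin\alpha)$ is positive, and
$$(\mathcal A+4)g=\cos^2\alpha\,\big[\,|\eta|\sec\alpha\,(K^2-3\tan^2\alpha)-2\lambda K\sec\alpha_1\big].$$
This is negative on $(0,m]$, because there $K\le4|\eta|$ and $\sec\alpha<2/\sqrt3$. On $(m,y_1)$ we have $\alpha<\alpha_1$, and since $y^2<\frac73$,
$$5.6K|\eta|-(K^2-3\tan^2\alpha)=0.4K^2-1.4\,yK\tan\alpha+3\tan^2\alpha\ge0 .$$
So $(\mathcal A+4)g$ is negative there too.

By the Hardy principle, $Q$ is positive on functions vanishing at $0$ and $\pm y_1$. These form a subspace of codimension three, so $E_3>4$. Lemma 2.1 supplies the growth conditions for a seed. ∎

The next inequality will exclude a resonance in §5. Let $\eta_1\in L^2(w\,dy)$ be the unique solution of
$$(\mathcal A+4)\eta_1=2\eta^2. \tag{3.3}$$
It is even. Define
$$J=\int\big(-2-4\eta^2+\tfrac{20}3\eta^4-24\eta^2\eta_1\big)w\,dy .$$

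**Lemma 3.3.** $\displaystyle J+\frac{16}{E_1}\int\eta^2w\,dy<0$.

*Proof.* Let $l$ be the length of the arc over $[0,b]$. On that arc $|\eta'|\le\eta'(b)\le\frac3{2b^2}$ and $\int|\eta'|=2A$. Hence
$$l\le b+\tfrac8{15}\min\big(1,\tfrac3{4b^2}\big)<1.7 .$$
Let $\mathcal Z$ consist of the even functions in the form domain that vanish at arclength $l/3$ and $l$ from the origin. We claim that
$$Q(v)\ge\int Wv^2w\quad\text{on }\mathcal Z,\qquad W=\begin{cases}1,&|y|<b,\\ 2\sin^2\alpha,&|y|>b.\end{cases} \tag{3.4}$$

On $[0,b]$ put $g=v\cos\alpha\,e^{-F/2}$. We have $F_{ss}=1+3\sin^2\alpha-\kappa^2$ and $\kappa\le\frac3{2m}<2$. So the contribution of this arc to $Q$ is
$$\int g_s^2-\big(\kappa^2+1+3\cos^2\alpha+\tfrac12F_{ss}-\tfrac14F_s^2\big)g^2\,ds\ \ge\ \Big(\big(\tfrac{3\pi}{2l}\big)^2-\tfrac{13}2\Big)\int g^2\ \ge\int g^2 .$$
On $(b,\infty)$, average the Hardy inequalities given by $\eta\sec\alpha$ and $\eta$, with weights $\frac23$ and $\frac13$. The resulting potential is
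$$2\sin^2\alpha+\tfrac23K\cos^2\alpha\,(\eta^{-1}\tan^2\alpha-K)\ge2\sin^2\alpha.$$
This proves (3.4).

The functional $\mathcal F(v)=2\int\eta^2vw-Q(v)$ has the critical point $v_*=-\eta_1/2$. The form $Q$ is negative definite on $\mathcal N=\operatorname{span}\{1,\eta'\}$. Hence $\mathcal N$ is complementary to $\mathcal Z$ among even functions, and some $v\in v_*+\mathcal N$ lies in $\mathcal Z$. Therefore
$$-\tfrac12\int\eta^2\eta_1w=\mathcal F(v_*)\le\mathcal F(v)\le\int\frac{\eta^4}Ww .$$
As $E_1>\frac34$, it suffices to prove
$$\int_0^\infty\Big(2-\tfrac{52}3\eta^2-\tfrac{20}3\eta^4-\frac{48\eta^4}W\Big)w\,dy>0. \tag{3.5}$$

On $[0,b]$ the integrand is positive, since $|\eta|<\frac4{15}$. On $[0,\frac12]$ we have $\eta^2\le y^2/3$ and $w\ge\frac{\sqrt3}2(1-\frac12y^2)$. So $[0,b]$ contributes at least
$$\frac{\sqrt3}2\int_0^{1/2}\big(2-\tfrac{61}9y^2-\tfrac{164}{27}y^4\big)dy>0.58 .$$

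On $(b,\infty)$ the bracket in (3.5) is at least $-45\eta^4-24\eta^4/\sin^2\alpha$. There $w\,dy=\cos\alpha\cot\alpha\,e^{-F}d\eta$, and $K>0$ gives $\cot\alpha\le y/(4\eta)$. Using $y^2e^{-y^2/2}\le2/e$, $y^4e^{-y^2/2}\le16/e^2$ and $1/\sin\alpha\le1+\frac12\cot^2\alpha$, we get
$$\int_b^\infty\eta^4w\,dy\le\int_0^\infty\frac{\eta^2}{8e}e^{-2\eta^2}d\eta<0.0073,$$
$$\int_b^\infty\frac{\eta^4w}{\sin^2\alpha}\,dy\le\int_0^\infty\Big(\frac{\eta^2}{8e}+\frac1{32e^2}\Big)e^{-2\eta^2}d\eta<0.0099 .$$
Since $45(0.0073)+24(0.0099)<0.57$, inequality (3.5) follows. ∎

## 4. Transplanting a seed

We consider two families of spaces $X$. Each has a probability measure, a weighted Laplacian $\Delta$, a compact symmetry group, and a map $\theta:X\to\mathbb R^k$ whose fibres are the orbits. We give $\mathbb R\times X$ the product metric and the additional density $e^{-\Phi(y)}$.

**(I)** Here $(k,a)=(1,4)$. Take $X=\mathbb R^d$ with measure proportional to $e^{-|x|^2}dx$ and group $O(d)$. Put
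$$\theta=\frac{|x|^2-d/2}{\sqrt{2d}},\qquad\Phi=\tfrac12y^2,\qquad P=d.$$
Then $\Delta\theta=-4\theta$ and $|\nabla\theta|^2=1+2\sqrt{2/d}\;\theta$.

**(II)** Here $(k,a)=(d,2)$ with $d$ fixed. Take the round sphere $X=S^\ell(\rho)\subset\mathbb R^{p_0}\times\dots\times\mathbb R^{p_d}$, where $\ell+1=\sum p_i$, with group $\prod O(p_i)$. Put $P=\min p_i$, and take either
$$\rho^2=\ell-\tfrac12,\qquad\Phi=\rho^2(e^{y/\rho}-1)-\rho y, \tag{IIa}$$
or
$$\rho^2=\ell,\qquad\Phi=\ell\log\cosh(y/\rho). \tag{IIb}$$
With $\beta_i=\sqrt{p_i/(\ell+1)}$, set $\theta_i=(|x_i|^2-\rho^2\beta_i^2)/(2\rho\beta_i)$. Then $\theta$ takes values in $\beta^\perp\cong\mathbb R^d$ and $\Delta\theta=-2(\ell+1)\rho^{-2}\theta$. For $\zeta\in\beta^\perp$,
$$|\nabla\langle\zeta,\theta\rangle|^2=|\zeta|^2+\sum_i\frac{2\theta_i\zeta_i^2}{\rho\beta_i}-\frac{4\langle\zeta,\theta\rangle^2}{\rho^2}.$$
For both choices of $\Phi$,
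$$y\le\Phi'(y)<0\quad\text{and}\quad0<\Phi''(y)<\frac{\ell-1}{\rho^2}=\operatorname{Ric}_X\qquad\text{for }y\le-2. \tag{4.1}$$

All limits in this section are taken as $P\to\infty$, uniformly in the other parameters. Constants $C$ do not depend on $X$. In both families $\Phi\to y^2/2$ locally smoothly. Writing $B(\theta)$ for the Gram matrix of the gradients of the components of $\theta$, we have
$$\begin{gathered}\Delta\theta=-(a+o(1))\theta,\qquad B\to I\text{ locally smoothly},\\ B\le(1+o(1)|\theta|)I,\qquad|\nabla^2\theta|_{\rm op}=o(1).\end{gathered} \tag{4.2}$$
Integrating $\Delta|\theta|^2$ shows that $\int|\theta|^2\le C$. For large $P$, the map $\theta$ is therefore a proper surjective submersion over any fixed ball. The density $\mathfrak m$ of its distribution solves $\operatorname{div}(\mathfrak mB)=-(a+o(1))\mathfrak m\theta$, so it converges locally smoothly to a Gaussian.

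Let $S$ be a seed of type $(k,a)$. Fix a transverse vector field $\xi$ along $S$ that equals $\partial_y$ for $|\theta|\ge R_0$. Write $S(v)=\{z+v(z)\xi(z):z\in S\}$ and $\pi(y,x)=(y,\theta(x))$.

**Proposition 4.1.** *In case (II), assume $\tau_0\le-4$. There is $R_1$ such that, for all large $P$, the space $\mathbb R\times X$ contains a smooth properly embedded stationary hypersurface $\Sigma=\pi^{-1}(S(v))$ with these properties.*

1. *$v\to0$ in $C^\infty_{\rm loc}(S)$.*
2. *Over $\{|\theta|\ge R_1\}\subset X$, $\Sigma$ is the graph of a smooth invariant function $\tau$ with $|\nabla\tau|\le\frac14$. In case (II), $\tau\le-3$.*
3. *In case (I), $v=O(d^{-1/2})$ both in $C^\infty_{\rm loc}(S)$ and in $H^1(X\cap\{|\theta|\ge R_1\})$. Also, $|\nabla\tau|$ is non-increasing in $|\theta|$ on each of $\{\theta\ge R_1\}$ and $\{\theta\le-R_1\}$.*

*Proof.* We solve a truncated equation by $L^2$ methods, and then remove the truncation by the maximum principle.

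**Step 1: the equation.** Let $M(v)$ be the weighted mean curvature of $\pi^{-1}(S(v))$ divided by the normal component of $\xi$. The weighted mean curvature of a level set of a function of $(y,\theta)$ is determined by $B$, $\Delta\theta$ and $\Phi$. So on compact subsets of $S$, $M$ is a quasilinear elliptic operator in $k$ variables. Its coefficients converge smoothly to those of the corresponding operator for $e^{-F}$.

Where $|\theta|\ge R_0$, with $\tau=\tau_0+v$ and derivatives taken on $X$,
$$M(v)=\Delta\tau-\frac{\nabla^2\tau(\nabla\tau,\nabla\tau)}{1+|\nabla\tau|^2}+\Phi'(\tau).$$
By (4.2) and the definition of a seed,
$$|\nabla\tau_0|^2\le C|\theta|^{-1}+o(1),\qquad|\nabla^2\tau_0|_{\rm op}\le C. \tag{4.3}$$
The error $f_0=M(0)$ tends to zero locally smoothly, and $|f_0|^2\le C(1+|\theta|)$. In case (I) the local convergence has rate $d^{-1/2}$, and on the graphical part
$$|f_0|\le|B-1||\tau_0''|+|B'||\tau_0'|\le Cd^{-1/2}.$$

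**Step 2: norms.** Give $\pi^{-1}(S)$ the density of $X$ and the complete metric $\varsigma(\theta)dy^2+g_X$. Here $\varsigma$ is a cutoff equal to $1$ for $|\theta|\le R_0$ and to $0$ for $|\theta|\ge R_0+1$. Let $\tilde\Delta$ be the weighted Laplacian and $\|\cdot\|$ the $L^2$ norm. Let $\mathcal H$ be the Hilbert space of invariant functions for which
$$\|v\|_*^2=\|\tilde\Delta v\|^2+\|v\|^2$$
is finite. This norm controls the $W^{2,2}$ norm on each compact subset of $S$. Moreover,
$$\|\nabla v\|+\big\||\theta|^{1/2}v\big\|+\|\nabla^2v\|_{L^2(|\theta|\ge R_0+2)}\le C\|v\|_*. \tag{4.4}$$
The Hessian bound, in the Hilbert–Schmidt norm, follows from a cutoff and Bochner's inequality $\|\nabla^2f\|\le\|\Delta f\|$ on $X$. For the weighted bound, put $\Theta=(1+|\theta|^2)^{1/2}$. By (4.2), $\tilde\Delta\Theta\le C-\Theta$ and $|\nabla\Theta|^2\le C\Theta$. Multiply the first inequality by $v^2$ and integrate by parts.

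For each $X$, the embedding $\mathcal H\subset H^1$ is compact by (4.4). Step 1 and the bound on $\int|\theta|^2$ give $\|f_0\|\to0$, with $\|f_0\|\le Cd^{-1/2}$ in case (I).

**Step 3: the linear problem.** Let $M'$ be the linearization of $M$ at $0$. By (4.3) and (4.4), the norm of $(M'-\tilde\Delta)v$ outside a large fixed ball in $\theta$ is at most $\frac12\|v\|_*+C\|v\|$. Using interior estimates inside that ball, we obtain
$$\|v\|_*\le C(\|M'v\|+\|v\|).$$
The same estimate holds for all convex combinations of $M'$ and $\tilde\Delta$. So $M'$ has Fredholm index zero.

Suppose $\|v\|=1$ and $\|M'v\|\to0$ along a sequence with $P\to\infty$. By (4.4) no mass escapes to infinity, so a subsequence has a nonzero limit $v$ on $S$. Then $v\langle\xi,\nu\rangle$ is a Jacobi field in $L^2(\mu)$, which is impossible on a seed. Hence for large $P$ the operator $M'$ is invertible, and
$$\|v\|_*\le C_0\|M'v\| .$$

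**Step 4: the truncated problem.** Let $\chi$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $0<\delta<\frac18$ put
$$T_\delta(p)=\chi(|p|/\delta)\,\frac{p\otimes p}{1+|p|^2}.$$
In case (I) let $\Psi=\Phi'$. In case (II) let $\Psi=\Phi'\circ\vartheta$, where $\vartheta$ is smooth, $\vartheta\le-2$, $0\le\vartheta'\le1$, and $\vartheta(t)=t$ for $t\le-3$. Define
$$M^{\rm out}(v)=\Delta\tau-T_\delta(\nabla\tau):\nabla^2\tau+\Psi(\tau).$$
Take $R\ge R_0+2$ so large that $|\nabla\tau_0|\le\delta$ on $\{|\theta|\ge R\}$ for large $P$. On that set, by (4.3), the remainder $N^{\rm out}(v)=M^{\rm out}(v)-f_0-M'v$ satisfies
$$|N^{\rm out}(v)|\le C\delta\,(|\nabla^2v|+|\nabla v|)+C|v| .$$
On the compact set $S\cap\{|\theta|\le R+1\}$, with $D$ the derivative on $S$, put
$$N^{\rm in}(v)=\chi\big(|(v,Dv)|/\delta'\big)\,\big(M(v)-f_0-M'v\big).$$
Then $|N^{\rm in}(v)|\le C(R)\delta'(|D^2v|+|Dv|+|v|)$.

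Join $N^{\rm in}$ and $N^{\rm out}$ by a partition of unity on $R\le|\theta|\le R+1$, and call the result $N$. By (4.4),
$$\|N(v)\|\le\big(C\delta+CR^{-1/2}+C(R)\delta'\big)\|v\|_*\le\frac{\|v\|_*}{2C_0},$$
provided we choose $\delta$, then $R$, then $\delta'$.

Thus $v\mapsto-M'^{-1}(f_0+N(v))$ preserves the closed ball of radius $2C_0\|f_0\|$ in $\mathcal H$. This map is weakly continuous on the ball. Indeed, weak convergence in $\mathcal H$ implies strong convergence in $H^1$, and $N$ is affine in the second derivatives, with bounded continuous coefficients and lower-order terms of linear growth. The Schauder–Tychonoff theorem gives a solution of
$$f_0+M'v+N(v)=0,\qquad\|v\|_*\le2C_0\|f_0\| .$$

**Step 5: removing the truncation.** On a compact subset of $S$, this is a linear equation for $v$ in $k$ variables, with right side $-f_0$ and bounded lower-order coefficients. Its principal coefficients are within $C\delta+C(R)\delta'$ of the smooth coefficients of $M'$. We choose $\delta$ and $\delta'$ small enough that this difference is absorbed in the Calderón–Zygmund estimates for exponents in $[2,k+1]$.

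Then $v\to0$ in $W^{2,k+1}_{\rm loc}(S)$, hence in $C^1_{\rm loc}(S)$, with rate $d^{-1/2}$ in case (I). So for large $P$ the truncations are inactive on $\{|\theta|\le R+2\}$. On $\{|\theta|=R+2\}$ we have $|\nabla\tau|\le2\delta$, and $\tau\le-3$ in case (II).

On $\{|\theta|>R+1\}$ the equation is $M^{\rm out}(v)=0$. With the weighted divergence it reads
$$\operatorname{div}\big(g(|\nabla\tau|)\nabla\tau\big)+g(|\nabla\tau|)\Psi(\tau)=0,\qquad\frac{g'(t)}{g(t)}=-\frac{t\,\chi(t/\delta)}{1+t^2},\quad g(0)=1.$$
This is uniformly elliptic, so $\tau$ is smooth by De Giorgi–Nash and Schauder theory. No uniformity in $X$ is needed here.

Suppose $|\nabla\tau|$ has a positive local maximum in this region. There $\nabla^2\tau(\nabla\tau,\cdot)=0$. Differentiating the equation in the direction $\nabla\tau$ gives, at that point,
$$0\ge\tfrac12(\Delta-T_\delta:\nabla^2)|\nabla\tau|^2\ge(\operatorname{Ric}-\Psi'(\tau))|\nabla\tau|^2,$$
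where $\operatorname{Ric}$ is the Bakry–Émery Ricci curvature. The curvature term involving $T_\delta$ vanishes because $T_\delta$ is a multiple of $\nabla\tau\otimes\nabla\tau$. In case (I), $\operatorname{Ric}-\Psi'=1$. In case (II) it is positive by (4.1). So no such maximum exists.

Put $R_1=R+2$. In case (II), $X$ is compact, so $|\nabla\tau|\le2\delta$ on $\{|\theta|\ge R_1\}$. Since $\Psi<0$, the function $\tau$ has no interior maximum either, so $\tau\le-3$.

In case (I), $\{\theta\le-R_1\}$ is a ball. Applying the maximum principle on smaller balls gives the stated monotonicity there. On the other component put $u=|x|$ and $z=|\tau_u|$. If $z$ failed to be non-increasing, it would be positive and non-decreasing from some point on. Then $|\tau|\le(u+C)z$, and the equation gives
$$z'\ge(2u-C)z-|\tau|\ge(u-C)z$$
for large $u$, with constants now allowed to depend on $d$. This implies $|\tau|\le Cz$, and so $z'\ge(2u-C)z$. That contradicts $\nabla\tau\in L^2$.

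So the truncation is inactive everywhere, and $M(v)=0$. Higher local estimates follow by Schauder theory. The hypersurface is embedded because $v$ is $C^1$-small on the compact part and the rest is a graph. ∎

## 5. Seeds diffeomorphic to $\mathbb R^d$

**Proposition 5.1.** *For every large $d$ there is an $O(d)$-invariant seed $S_d$ of type $(d,2)$ with $\tau_0\le-4$. It is isotopic, with compact support, to an entire graph over $\mathbb R^d$. The function $y$ attains its maximum on $S_d$ at a single point, and this maximum is positive and nondegenerate.*

*Proof.* Apply Proposition 4.1(I) to the planar seed. We get a hypersurface of revolution in $\mathbb R\times\mathbb R^d$ that is stationary for $e^{-y^2/2-|x|^2}$. The seed $S_d$ will be its reflection under $y\mapsto-y$. In this proof $\theta$ keeps its meaning from (I). Put
$$c=d-1,\qquad u=|x|,\qquad u_0=\sqrt{c/2},\qquad\varepsilon=1/u_0,\qquad\hat\eta=u-u_0 .$$
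On compact sets, $\theta=\hat\eta+\varepsilon(\frac12\hat\eta^2-\frac14)+O(\varepsilon^2)$.

**Step 1: shape.** Call the two parts $\{\pm\theta\ge R_1\}$ the *tails*. Enlarging $R_1$, we may assume $|y|\ge4$ where the tails begin. By the monotonicity of $|\tau_u|$, a first zero of $\tau_u$ with $u>0$ would make $\tau$ a nonzero constant on an interval. This contradicts the equation. So $\tau_u>0$ on both tails, and the whole profile is a graph $u=u(y)$.

On each tail $y$ and $h$ have the same sign, and $yK\ge0$ by the same monotonicity. The inner tail closes up on the axis. There $y$ has its unique minimum, and $d\,\tau''(0)=-\tau(0)>0$. Lemma 2.1 applies to the outer tail.

The non-graphical part of the profile is an embedded arc crossing a strip $u_1\le u\le u_2$ with $u_1>0$. It can be straightened to a graph over $u$ by an isotopy with compact support in the strip. It remains to prove that $L$ has no kernel.

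**Step 2: harmonics of degree 0 and 1.** Let $U=\int_{u_0}^uh$ and $d\mu=e^{-y^2/2-U}ds$. On spherical harmonics of degree $i$, the form of $-L$ is
$$Q_i(f)=\int\Big[f_s^2+\Big(\frac{i(i+d-2)}{u^2}-\kappa^2-\frac{c\cos^2\alpha}{u^2}-1-\cos^2\alpha\Big)f^2\Big]d\mu .$$
We have $\mathcal L(\frac12\hat\eta^2)=\sin^2\alpha-\hat\eta h\le1-2\hat\eta^2$. Multiplying by $f^2$ and integrating by parts gives
$$\int\hat\eta^2f^2d\mu\le\int(f_s^2+f^2)\,d\mu. \tag{5.1}$$

On the tails, (2.1) and Proposition 4.1(2) give
$$|\kappa|+|h|\cos\alpha\le|y|\le C+\tfrac14|\hat\eta|.$$
If $u^2\le c/4$ then $|h|\ge c/(2u)$, and otherwise $c/u^2\le4$. Hence $\kappa^2+cu^{-2}\cos^2\alpha\le C+\frac14\hat\eta^2$ everywhere. By (5.1),
$$\int(f_s^2+\hat\eta^2f^2)\,d\mu\le C\Big(Q_i(f)+C\int f^2d\mu\Big), \tag{5.2}$$
uniformly in $d$.

For fixed $i$, the coefficients of $Q_i$ converge locally to those of the planar operator $-L+2i$. By (5.2), functions of bounded energy lose no mass at infinity. By min–max, the eigenvalues of $Q_i$ converge to $E_j-4+2i$. Lemma 3.2 now shows that $Q_0$ and $Q_1$ have no kernel for large $d$.

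For $i=2$ the lowest eigenvalue tends to zero, so we need the next order. Since $Q_i\ge Q_2$ for $i\ge2$, it suffices to prove $Q_2>0$.

**Step 3: an expansion.** By $L\nu_\theta=2\nu_\theta$, the positive function $\cos\alpha$ is the ground state of $Q_1$, with eigenvalue $-2$. With $w_d=\cos\alpha\,e^{-y^2/2-U}$ we therefore have
$$Q_2(\psi\cos\alpha)=\int(\cos^2\alpha\,\psi'^2-V\psi^2)\,w_d\,dy,\qquad V=2-\frac{d+1}{u^2}.$$
We claim that
$$\varepsilon^{-2}\int Vw_d\to J,\qquad\varepsilon^{-2}\int V^2w_d\to16\int\eta^2w. \tag{5.3}$$

On compact sets,
$$h=4\hat\eta-2\varepsilon\hat\eta^2+O(\varepsilon^2),\qquad V=4\varepsilon\hat\eta-\varepsilon^2(2+6\hat\eta^2)+O(\varepsilon^3).$$
By Proposition 4.1(3), $(\hat\eta-\eta)/\varepsilon$ is bounded in $C^\infty_{\rm loc}$ as a function of $y$, and its subsequential limits lie in $L^2(w\,dy)$. Linearizing (2.1) shows that these limits solve (3.3). Hence, locally smoothly,
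$$\hat\eta=\eta+\varepsilon\eta_1+o(\varepsilon),\qquad\frac{w_d}w=1+\varepsilon\big(-\cos^2\alpha\,\eta'\eta_1'-4\eta\eta_1+\tfrac23\eta^3\big)+o(\varepsilon).$$

Insert the cutoff $\chi(|\theta|/R)$ into $\int Vw_d$. The term of order $\varepsilon$ vanishes because $\eta$ is odd. As $R\to\infty$, the coefficient of $\varepsilon^2$ tends to
$$\int\Big(-2-6\eta^2+4\eta_1-4\cos^2\alpha\,\eta\eta'\eta_1'-16\eta^2\eta_1+\tfrac83\eta^4\Big)w .$$
The terms containing $\chi'$ disappear because $\eta_1\in L^2(w\,dy)$. Testing (3.3) against $1$ and against $\eta^2/2$ gives
$$\int4\eta_1w=\int2\eta^2w,\qquad-\int\cos^2\alpha\,\eta\eta'\eta_1'\,w=\int(\eta^4-2\eta^2\eta_1)w .$$
So the limiting coefficient is $J$.

We must show that the part of $\int Vw_d$ carrying the factor $1-\chi$ is negligible. On the tails, $w_d\,dy$ is a bounded constant times $\Lambda(\tau,|\nabla\tau|)$ times the probability measure of $X$, where
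$$\Lambda(\tau,t)=t^2(1+t^2)^{-1/2}e^{-\tau^2/2}.$$
This function is bounded and Lipschitz for $t\le1$. Put $\bar\varepsilon=\sqrt{2/d}=\varepsilon+O(\varepsilon^3)$. We use three facts.

* We have $V=(4\bar\varepsilon\theta-\bar\varepsilon^2)/(1+2\bar\varepsilon\theta)$. Each moment of $\theta$ and of $(1+2\bar\varepsilon\theta)^{-1}=d/(2|x|^2)$ stays bounded as $d\to\infty$. So $V=4\varepsilon\theta+O(\varepsilon^2)$ in $L^2(X)$.
* By Proposition 4.1(3), $\Lambda(\tau,|\nabla\tau|)=\Lambda_0(\theta)+O(\varepsilon)$ in $L^2$ on the tails. Here $\Lambda_0=\Lambda(\tau_0,|\tau_0'|)$ is bounded and even.
* The density of $\theta$ is proportional to $(1+2\bar\varepsilon\theta)^{d/2-1}e^{-2\theta/\bar\varepsilon}$. For $|\theta|\le\varepsilon^{-1/4}$ this equals $e^{-2\theta^2}\big(1+O(\varepsilon(|\theta|+|\theta|^3))\big)$. The remaining range contributes $O(\varepsilon^2)$ to $\int|\theta|$.

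Since $\theta\Lambda_0(1-\chi)$ is odd, these facts and Cauchy–Schwarz bound the part in question by $\varepsilon^2(o_R(1)+o_d(1))$. This proves the first limit in (5.3). The second follows from the first of the three facts and local convergence.

**Step 4: positivity of $Q_2$.** Write $\psi=t+\phi$ with $t$ constant and $\int\phi\,w_d=0$. Put $\mathcal D^2=\int\cos^2\alpha\,\phi'^2w_d$. The convergence of the spectrum of $Q_1$ gives
$$\int\phi^2w_d\le(E_1^{-1}+o(1))\mathcal D^2 .$$
Since $V\le h/u\le4\varepsilon|\hat\eta|$, inequality (5.2) for $i=1$ gives $\int V\phi^2w_d\le C\varepsilon\mathcal D^2$. By (5.3),
$$Q_2(\psi\cos\alpha)\ge(1-C\varepsilon)\mathcal D^2-2\Big(\frac{16}{E_1}\int\eta^2w+o(1)\Big)^{1/2}\varepsilon|t|\,\mathcal D-(J+o(1))\varepsilon^2t^2 .$$
By Lemma 3.3, this form in $(\mathcal D,\varepsilon|t|)$ is positive definite for large $d$. ∎

## 6. Proofs of the theorems

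Fix a large $d$ and apply Proposition 4.1(II) to $S_d$. There is $p_*=p_*(d)$ such that, whenever all $p_i\ge p_*$, we obtain a closed embedded stationary hypersurface $\Sigma\subset\mathbb R\times X$. For $p_*$ large it has two further properties.

**(T)** *$\Sigma$ is isotopic to a graph over $X$.* Follow $S_d(tv)$ as $t$ goes from $1$ to $0$, and then the isotopy of Proposition 5.1. All these hypersurfaces are graphs outside one fixed ball, and over that ball $\theta$ is a proper submersion. So their preimages under $\pi$ form a smooth isotopy.

**(M)** *The set where $y$ is maximal on $\Sigma$ is a submanifold of codimension $d$ in $\Sigma$.* By Proposition 4.1(1) and (2), the unique nondegenerate maximum of $y$ on $S_d$ persists. Its preimage is one regular fibre of $\theta$.

### Proof of Theorem A

Take $p_1=\dots=p_d=p_*$ and $r=dp_*$. Let $n+1=2\ell$ be a multiple of $2^r$, large enough that $p_0=\ell+1-r\ge p_*$. Use (IIa), so that $2\rho=\sqrt{2n}$.

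There are symmetric matrices $C_1,\dots,C_r$ on $\mathbb R^{n+1}$ with $C_iC_j+C_jC_i=2\delta_{ij}I$. For example, take
$$C_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I .$$
On $X'=S^n(2\rho)$ put $q_i(z)=\langle C_iz,z\rangle/(4\rho)$. The $C_i$ are traceless and $\langle C_iz,C_jz\rangle=\delta_{ij}|z|^2$. Therefore $|q|\le\rho$ and
$$\Delta q_i=-\frac\ell{\rho^2}\,q_i,\qquad\langle\nabla q_i,\nabla q_j\rangle=\delta_{ij}-\frac{q_iq_j}{\rho^2}. \tag{6.1}$$
The $r$ linear coordinates $q=(x_1,\dots,x_d)\in\mathbb R^r$ on $X=S^\ell(\rho)$ satisfy exactly the same identities.

The hypersurface $\Sigma$ is locally a regular level set of a smooth function of $(y,q)$. Over the fixed ball this holds because $\theta$ is a polynomial in $q$. On the graphical part it follows from the $O(p_0)$-invariance of $\tau$ and Whitney's theorem on smooth even functions.

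The same functions of $(y,q)$ define a closed embedded hypersurface $\Sigma'\subset\mathbb R\times X'$. By (6.1), their gradient lengths and the weighted mean curvatures of their level sets are unchanged. So $\Sigma'$ is smooth and stationary for $e^{-\Phi}$. The map $\theta(q)$ on $X'$ has the same Laplacian and Gram matrix as on $X$. It is therefore again a surjective submersion over the fixed ball, and (T) and (M) hold for $\Sigma'$.

Now identify $\mathbb R\times X'$ with $\mathbb R^{n+1}\setminus\{0\}$ by $x=e^{y/(2\rho)}z$. The Euclidean metric becomes $e^{y/\rho}(dy^2+g_{X'})$. Since $n=2\rho^2$, the Gaussian area element $e^{-|x|^2/4}dA$ becomes
$$e^{\rho y-\rho^2e^{y/\rho}}dA_{\rm prod}=e^{-\rho^2}e^{-\Phi(y)}dA_{\rm prod}.$$
So $\Sigma'$ is a closed embedded self-shrinker. By (T) it is isotopic to a radial graph, and hence to the round $S^n$. By (M), $|x|$ is maximal exactly on a submanifold of codimension $d$, so $\Sigma'$ is not round.

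A congruence between closed self-shrinkers fixes the origin, which is their extinction point. Hence different values of $d$ give non-congruent examples. Take $N$ large values of $d$, and choose $k_0$ large enough for all of them. ∎

### Proof of Theorem B

Given $n\ge dp_*$, fix $p_1,\dots,p_d\ge p_*$ with sum $n$, and let $p_0\to\infty$. View $\Sigma$ in the variables $(y,q)$, where $q=(x_1,\dots,x_d)\in\mathbb R^n$. By (6.1), the equation converges locally smoothly to the stationarity equation for $e^{-(y^2+|q|^2)/2}$. Also $\theta$ converges to the proper map with components $(|x_i|^2-p_i)/(2\sqrt{p_i})$, $1\le i\le d$. This map is a submersion over the fixed ball if $p_*$ is large.

For $p_*$ large, $v$ is $C^3$-small on the compact part, uniformly in $p_0$. Elsewhere $|\nabla\tau|\le\frac14$, so interior estimates in the fixed dimension $n$ apply. A subsequence therefore converges to a smooth properly embedded stationary hypersurface of the same form $\pi^{-1}(S_d(v))$.

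The argument for (T) shows that the limit is diffeomorphic to $\mathbb R^n$. On it, $y$ attains a maximum and is not constant, so it is not a hyperplane. Dilating by $\sqrt2$ gives the required self-shrinker. ∎

### Proof of Theorem C

For large $n$, write $n+1=p_0+\dots+p_d$ with all $p_i\ge p_*$, and use (IIb) with $\ell=n$. The metric $\cosh^{-2}(y/\rho)\,(dy^2+g_X)$ is that of $S^{n+1}(\rho)$ with two poles removed. Its hypersurface area element is $e^{-\Phi}dA_{\rm prod}$. So $\Sigma$ is minimal. It is a hypersphere by (T), and it is not an equator by (M).

Let $e$ be the polar axis direction and $\mathcal G$ the identity component of the symmetry group of $\Sigma$. We claim that $\mathcal G$ fixes $e$. Each irreducible module $e\wedge\mathbb R^{p_i}$ of $\prod SO(p_i)$ occurs just once in $\mathfrak{so}(n+2)$. If $\mathcal G$ moved $e$, its Lie algebra would therefore contain one of these modules. A half-turn in a plane spanned by $e$ and a vector of $\mathbb R^{p_i}$, composed with a reflection in $O(p_i)$, would then make $\Sigma$ invariant under $y\mapsto-y$. This contradicts Proposition 4.1(2).

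Thus $\Sigma$ determines the axis $\mathbb Re$ as the fixed line of $\mathcal G$, and so it determines $y$ up to sign. By (M), a congruence class contains the examples for at most two values of $d$. Taking $2N$ values of $d$ completes the proof. ∎

## References

- [Br] S. Brendle, *Embedded self-similar shrinkers of genus 0*, Ann. of Math. 183 (2016), 715–728.
- [CLW] Q.-M. Cheng, J. Lai, G. Wei, *Examples of compact embedded λ-hypersurfaces*, arXiv:2205.00128.
- [DK] G. Drugan, S. Kleene, *Immersed self-shrinkers*, Trans. Amer. Math. Soc. 369 (2017).
- [Du] X. Duan, *Uniqueness of the embedded self-shrinking torus of revolution in ℝ³*, arXiv:2612.01802.
- [FKM] D. Ferus, H. Karcher, H. F. Münzner, *Cliffordalgebren und neue isoparametrische Hyperflächen*, Math. Z. 177 (1981).
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.
- [Hs] W.-Y. Hsiang, *Minimal cones and the spherical Bernstein problem*, I: Ann. of Math. 118 (1983); II: Invent. Math. 74 (1983).
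- [Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990), 285–299.
- [KM] S. Kleene, N. M. Møller, *Self-shrinkers with a rotational symmetry*, Trans. Amer. Math. Soc. 366 (2014), 3943–3963.
- [LU] O. Ladyzhenskaya, N. Ural'tseva, *Linear and Quasilinear Elliptic Equations*, Academic Press.
- [MMM] J. M. S. Ma, A. Muhammad, N. M. Møller, *Entropy bounds, compactness and finiteness theorems for embedded self-shrinkers with rotational symmetry*, arXiv:2202.08641.
- [Pa] S. Palasek, *A shrinking torus without rotational symmetry*, arXiv:2611.41789.
- [Pe] P. Peng, *On the uniqueness of Angenent's torus among reflection-symmetric self-shrinkers of revolution*, arXiv:2612.06287.
- [PW] O. Perdomo, G. Wei, *Kleene–Møller's conjecture on compact embedded rotational self-shrinker*, arXiv:2612.03285.
- [QWZ] Z. Qin, T. Wang, X. Zhou, *Chern's spherical Bernstein problem in odd dimensions*, arXiv:2612.11652.
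- [Ra] M. Radeschi, *Clifford algebras and new singular Riemannian foliations in spheres*, Geom. Funct. Anal. 24 (2014).
- [To] P. Tomter, *The spherical Bernstein problem in even dimensions and related problems*, Acta Math. 158 (1987).
- [Zh] Y. Zhang, *Minimal products via weighted spheres*, arXiv:2609.24886.
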